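\documentclass[10pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sC}{{\mathsf C}}
\newcommand{\sd}{{\mathsf d}}
\newcommand{\st}{{\mathsf t}}
\newcommand{\sv}{{\mathsf v}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tchi}{\tilde\chi}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{$\qquad\square$\medskip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
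\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\title{Equipartition of modes and retrieval of the Green's function\\
for the elastic wave equation in rough random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We treat isotropic elasticity with bounded measurable coefficients that have small random fluctuations. We prove that after many scatterings the energy diffuses and is shared between $S$ and $P$ waves in the ratio $2(c_P/c_S)^3$. We then prove that the cross correlation of two late records of a single source converges to the Green's function between the receivers, including the waves reflected and converted by an arbitrary inclusion. Both results rest on a derivation of the radiative transport equations, beyond the mean free time, for symmetric hyperbolic systems of constant multiplicity.
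\end{abstract}

\section{Introduction}

We study the displacement $w$ of an isotropic elastic solid that fills $\R^3$,
\begin{equation}\label{elastic}
\rho\,\partial_t^2w=\dv(\sC\,\nabla^sw)\,,\qquad w|_{t=0}=w_0\,,\qquad \partial_tw|_{t=0}=w_1\,.
\end{equation}
Here $\nabla^s$ is the symmetric gradient, $\sC e=2\mu e+\lambda(\tr e)I$, and the data $w_0\in H^1$, $w_1\in L^2$ are compactly supported and not both zero. The $P$ and $S$ modes of $w$ are its curl free and divergence free parts. For constant $\rho$ and $\mu,\lambda\in C^{1,1}$, Brytik, de Hoop, Smith and Uhlmann (2011) proved that the coupling of these modes gains one derivative, so that waves much shorter than the heterogeneities keep their type. The Earth, however, is rough on the scale of a wavelength, and in the late part of a seismogram, the coda, the modes are thoroughly mixed. Our purpose is to derive from \eqref{elastic} the two laws on which imaging with the coda is based.

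With $\kappa=\lambda+\frac23\mu$ the bulk modulus, and $\rho_0,\mu_0,\kappa_0$ positive constants, we take
\begin{equation}\label{medium}
\rho=\rho_0(1+\eps\nu_\rho)\,,\qquad \mu^{-1}=\mu_0^{-1}(1+\eps\nu_\mu)\,,\qquad \kappa^{-1}=\kappa_0^{-1}(1+\eps\nu_\kappa)\,.
\end{equation}
The random fields $\nu_\rho,\nu_\mu,\nu_\kappa$ are centered and bounded by $1$. Their joint law is invariant under translations and rotations, and they have finite range in the sense of Section 2. No smoothness is required; they may, for example, take one value on a Poisson union of unit balls and another off it. We assume that $\nu_\rho$ and $\nu_\mu$ do not both vanish, and write $c_P$, $c_S$ for the wave speeds at $\eps=0$.

The mean free time is of order $\eps^{-2}$. Fix a small $\delta>0$, and set
\begin{equation}\label{scales}
t_*=\eps^{-2-\delta}\,,\qquad L=\eps^{-2-\delta/2}\,.
\end{equation}
Our first result, Theorem \ref{thm:equi}, is that the energy at time $t_*$ has a diffusive profile on the scale $L$, and that the energies of the two modes satisfy
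$$
{\mathcal E}_S(t_*)/{\mathcal E}_P(t_*)\longrightarrow 2\,(c_P/c_S)^3
$$
in probability as $\eps\to0$, whatever the data.

The main result concerns the field at the scale of a wavelength. Place two receivers $g_1,g_2$ and an inclusion at fixed positions. The inclusion may have any contrast, and its coefficients may be anisotropic and merely measurable. Move the source to the point $LX$, and let $y_1(t)$, $y_2(t)$ be the band-pass filtered records. We prove that
\begin{equation}\label{main}
\frac{2L^3}{t_*}\int_{t_*/2}^{t_*}y_1(t+s)\,\overline{y_2(t)}\,dt\;\longrightarrow\;
\frac1\pi\int e^{-i\omega s}\,m_X(\omega)\,\bigl\la g_1,\im G_U(\omega+i0)\,g_2\bigr\ra\,d\omega\,.
\end{equation}
Here $G_U$ is the Green's function of the background medium together with the inclusion, and $m_X\ge0$ is an explicit scalar that depends on neither the receivers nor the inclusion. The right side is thus the filtered signal that the first receiver would record if the second were a source. The left side uses one source and one realization of the medium. The convergence is in probability, with $X$ drawn from any density; the exact statement is Theorem \ref{thm:coda}.

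Both results start from Theorem \ref{thm:transport}. It states that the phase space energy density of a weakly random symmetric hyperbolic system, in any dimension $n\ge2$, is self-averaging and obeys a system of radiative transport equations up to time $\eps^{-2-\gamma}$. The theorem allows several speeds and polarizations, and applies to acoustics and Maxwell's equations as well.

The equipartition law was predicted by Weaver (1982). Ryzhik, Papanicolaou and Keller (1996) obtained the transport equations by a formal expansion and deduced the law from them, and Hennino et al.~(2001) observed equipartition in seismic data. The emergence of the Green's function from correlations was found experimentally by Lobkis and Weaver (2001), and in the seismic coda by Campillo and Paul (2003). The explanations known to us assume random noise sources, as in Bardos, Garnier and Papanicolaou (2008) and Colin de Verdi\`ere (2009), or a paraxial model, as in de Hoop and S{\o}lna (2009), or a field that is already equipartitioned, as in Margerin and Sato (2011).

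Rigorous kinetic limits in time independent media begin with Spohn (1977) and Erd\H os and Yau (2000) for the Schr\"odinger equation, for which Erd\H os, Salmhofer and Yau (2008) reached diffusive times. Lukkarinen and Spohn (2007) treated a harmonic lattice, and Butz (2015) the scalar wave equation, both on the scale of the mean free time. These works use graph expansions. Black, Drogin and Hern\'andez (2025) replaced the graphs by self-consistent equations, and proved diffusion in a time averaged sense for the Gaussian Anderson model on $\Z^d$. Section 2 follows their strategy: a random matrix bound above the energy scale $\eps^2$, its transfer to smaller scales, and concentration by means of an $\ell^4$ estimate. We adapt it to systems in the continuum with rough, non-Gaussian coefficients. In Section 3, terms coupling different speeds at the same wave vector are removed by the commutator device that underlies the conjugation in Brytik et al.~(2011).

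A transport equation controls only averages over a very large number of wavelengths, so \eqref{main} needs a further argument. We supply it through a Hilbert--Schmidt estimate for products of two scattered waves, Lemma \ref{lem:HS}. This shows that the scattered field cannot concentrate, that different frequencies decorrelate, and that the mean intensity has no fine structure. To our knowledge, neither equipartition of $P$ and $S$ energy nor \eqref{main} has previously been derived rigorously from \eqref{elastic}.

\bigskip
\noindent{\bf\Large Notation.}
\medskip

We write $D=-i\nabla$, $\la x\ra=(1+|x|^2)^{1/2}$, and $\|\cdot\|$ for the $L^2$ norm and its operator norm. Inner products are antilinear in the first slot, and $\delta_\omega$ is the Dirac mass at $\omega$. For $j\in\Z^n$, $\chi_j$ is the indicator of the cell $j+[0,1)^n$, and
$$
\|u\|_q=\bigl\|\,\|\chi_ju\|\,\bigr\|_{\ell^q_j}\,,\qquad \|B\|_*=\sup_{j,l}\,\la j-l\ra^{n+2}\|\chi_jB\chi_l\|\,.
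$$
Thus $\|u\|_q\le\|u\|_{L^q}$ for $q\ge2$, and $\|BB'\|_*\lesssim\|B\|_*\|B'\|_*$.

Throughout, $\delta$ is small and $\eps$ is small depending on $\delta$. We write $A\lessapprox B$ if $A\le C_\delta\,\eps^{-C\delta}B$ with $C$ independent of $\delta$. A quantity is negligible if it is $O(\eps^m)$ for every $m$. We write $A\prec B$ if $A\lessapprox B$ outside an event of negligible probability, uniformly in the remaining parameters. Our random quantities are all bounded by a power of $\eps^{-1}$, so for the deterministic bounds $B$ that occur, $A\prec B$ is equivalent to the same bound on every $L^q(\PP)$ norm, with $C$ independent of $q$.

\section{The Resolvent of the Random System}

In this section and the next we work on $\R^n$, $n\ge2$, with the system
\begin{equation}\label{system}
M(x)\,i\partial_tu=Hu\,,\qquad M=I+\eps V\,,\qquad H=h(D)\,.
\end{equation}
The Hermitian matrix $h(\xi)$ is linear in $\xi$. We assume that for $\xi\ne0$ its distinct eigenvalues $\tau_\alpha(\xi)$ have constant multiplicity, and that each vanishes either identically or nowhere. The eigenprojections are $\Pi_\alpha(\xi)$.

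The field $V(x)$ is jointly measurable, Hermitian and stationary, with $|V|\le1$ and $\E V=0$. It has finite range in the following sense: there are independent random elements $Z_l$, $l\in\Z^n$, and an integer $r_0$, such that $\chi_jV$ is a function of the $Z_l$ with $|l-j|_\infty\le r_0$. We let $\tchi_j$ be the sum of the $\chi_l$ with $|l-j|_\infty\le4r_0$.

Fix $\omega_0>1$. Let $\Omega=\{\omega_0^{-1}\le|\omega|\le\omega_0\}$, and let $\Omega'$ be the same set with $2\omega_0$ in place of $\omega_0$. For $\omega\in\Omega'$ we put $\eta=\eps^{2+\delta}$, $\eta_1=\eps^{2-\delta}$, $z=\omega+i\eta$, and
$$
G=G(z)=(H-zM)^{-1}\,,\qquad G_0(z)=(H-z)^{-1}\,,\qquad \bG=\E\,G\,.
$$
The operator $\cH=M^{-1}H$ is self-adjoint for the form $\la u,Mu\ra$, and $G=(\cH-z)^{-1}M^{-1}$. Hence, for every realization,
\begin{equation}\label{basic}
\|G\|\lesssim\eta^{-1}\,,\qquad \eta\int\|GF\|^2\,d\omega\lesssim\|F\|^2\,,\qquad
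\|\chi_jG\chi_l\|\lesssim\eta^{-1}e^{-c\eta|j-l|}\,.
\end{equation}
The last bound holds because conjugation by $e^\varphi$, with $|\nabla\varphi|\le c\eta$, changes $H$ by $O(c\eta)$. If $f$ is supported in $|x|\le\eps^{-3}$, the cells with $|j|>\eps^{-4}$ therefore contribute negligibly to sums whose terms contain $\tchi_jGf$, and we discard them without comment.

Let $p\in C_c^\infty(\R^n\setminus0)$ be radial and nonnegative, and equal to $1$ near each set $\{\tau_\alpha\in\Omega'\}$. Let $W=W_\omega$ be the scalar Fourier multiplier
$$
W(\xi)=1+p(\xi)\sum_\alpha\bigl(|\tau_\alpha(\xi)-\omega|+\eta_1\bigr)^{-1/2}.
$$
If $\tau_\alpha\ne0$, then $\{|\tau_\alpha|=1\}$ is a compact real analytic hypersurface, hence of finite type. Its Fourier extension operator thus maps $L^2$ into $L^q$ for some finite $q>4$; see Stein (1993), Chapter VIII, \S4. Integrating over the dilates of these surfaces, and applying Cauchy--Schwarz in the dilation parameter, gives $\|Wf\|_\infty\le\|Wf\|_q\lesssim|\log\eps|^{1/2}\|f\|$. Also $\|W\|\lesssim\eta_1^{-1/2}$. Since $q$ is finite, interpolation yields $\sigma\in(0,\frac14]$, depending only on $h$, for which the first of the following bounds holds; the second is Plancherel's theorem:
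\begin{equation}\label{Wbounds}
\|Wf\|_4\lessapprox\eps^{\sigma-1/2}\|f\|\,,\qquad \int_{\Omega'}\|W_\omega f\|^2\,d\omega\lessapprox\|f\|^2\,.
\end{equation}

\begin{lemma}\label{lem:apriori}
Let $\Lambda$ be a ball of radius $\eps^{-5}$. Outside an event of negligible probability, there is for every $\omega\in\Omega'$ an operator $Y$ with $\|Y\|\lesssim\eps^{-2\delta}$, such that $(G-WYW)1_\Lambda$ and $1_\Lambda(G-WYW)$ have negligible norm.
\end{lemma}

\pf Let $\Lambda'$ be the union of the cells that meet the double of $\Lambda$. By \eqref{basic} and the resolvent identity we may replace $V$ by $1_{\Lambda'}V$, and we then bound $Y=W^{-1}GW^{-1}$. Put $W_1=W-1$ and $X_j=W_1\chi_jVW_1$. These operators are centered, self-adjoint and of trace class, and
$$
\sum_jX_j^2\le\sum_{j\in\Lambda'}\|\chi_jW_1\|^2\,W_1\chi_jW_1\le C|\log\eps|\,W_11_{\Lambda'}W_1\,.
$$
The right side has norm $O(|\log\eps|/\eta_1)$ and trace at most $\eps^{-C}$. The $X_j$ split into $(2r_0+1)^n$ families, each with independent members. On each family, symmetrization and the noncommutative Khintchine inequality of Lust-Piquard (1986) give $\E\tr(\sum X_j)^{2k}\le C_k\,\E\tr(\sum X_j^2)^k$. Therefore
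$$
\E\,\|W_1VW_1\|^{2k}\le C_k\,\eps^{-C}\bigl(|\log\eps|/\eta_1\bigr)^k\quad\text{for all }k\,.
$$
Since $\|WVW-W_1VW_1\|\lesssim\eta_1^{-1/2}$, we have $\eps\|WVW\|\lesssim\eps^{\delta/4}$ outside a negligible event. This holds for all $\omega$ at once, because $W$ changes by a bounded factor when $\omega$ moves by $\eta_1$.

Let $z_1=\omega+i\eta_1$ and $G_1=G(z_1)$. The multiplier $W^{-1}G_0(z_1)W^{-1}$ is uniformly bounded, so the identity $G_1=G_0(z_1)+\eps z_1G_0(z_1)VG_1$ gives $\|W^{-1}G_1W^{-1}\|\lesssim1$. Finally,
$$
G=G_1+(z-z_1)\,G_1\bigl(M+(z-z_1)MGM\bigr)G_1\,,
$$
and $\eta_1\|W\|^2\lesssim1$, whence $\|Y\|\lesssim\eta_1/\eta$. \epf

It follows that, for $f$ supported in $\Lambda$,
\begin{equation}\label{Gbounds}
\|Gf\|\prec\eps^{-1}\|Wf\|\,,\qquad \|Gf\|_4\prec\eps^{\sigma-1/2}\|Wf\|\,,\qquad \sup_j\|\chi_jG\chi_l\|\prec1\,.
\end{equation}
The same bounds hold for $G^*$, and the first two hold for $1_\Lambda G^*g$ with arbitrary random $g$.

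We next change the medium near one cell. Let $\phi=Gf$, and let $\phi'$ be the corresponding field for a medium $V'$, $|V'|\le1$, that agrees with $V$ off the support of $\tchi_j$. Then $\phi-\phi'=Gr$, with $r=\eps z(V-V')\phi'$. Since $\eps\|\tchi_jG\tchi_j\|$ is small by \eqref{Gbounds}, we have $\|\tchi_j\phi'\|\le2\|\tchi_j\phi\|$, and so
\begin{equation}\label{local}
\|r\|\prec\eps\|\tchi_j\phi\|\,,\qquad \|\phi-\phi'\|_\infty\prec\eps\|\tchi_j\phi\|\,,
\end{equation}
with an exceptional event that depends on neither $V'$ nor $\omega$.

A superscript $j$ will mean that $Z_j$ is replaced by an independent copy, and we write $\phi-\phi^j=Gr_j$. We use the Efron--Stein inequalities
\begin{equation}\label{ES}
\|F-\E F\|_{L^q(\PP)}\le C_q\Bigl\|\Bigl(\sum_j|F-F^j|^2\Bigr)^{1/2}\Bigr\|_{L^q(\PP)}\,,\qquad
\Var F\le\sum_j\E\,(F-F^j)_+^2\,,
\end{equation}
the first for $2\le q<\infty$ and the second for real $F$. See Boucheron et al.~(2005); they extend to countably many variables by martingale convergence.

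\begin{lemma}\label{lem:conc}
For all $j,l$ we have $\|\chi_j(G-\bG)\chi_l\|\prec\eps^{2\sigma}$.
\end{lemma}

\pf If $f$ and $g$ are each supported in one cell, then $\|Wf\|\lessapprox\|f\|$ and $\|Wg\|\lessapprox\|g\|$, and
$$
\Bigl(\sum_k|\la G^*g,r_k\ra|^2\Bigr)^{1/2}\prec\eps\,\|G^*g\|_4\|Gf\|_4\prec\eps^{2\sigma}\|f\|\,\|g\|\,.
$$
By \eqref{ES} and Minkowski's inequality, $|\la g,(G-\bG)f\ra|\prec\eps^{2\sigma}\|f\|_1\|g\|_1$ for all deterministic $f,g$. With $P=p(D)$, this bounds the integral kernel of $P(G-\bG)P$, and hence the Hilbert--Schmidt norm of each of its blocks.

The multiplier $R=(1-P)G_0(z)$ is a smooth symbol of order zero, so $\|R\|_*\lesssim1$. Put $Q_1=(I-\eps zRV)^{-1}$ and $Q_2=(I-\eps zVR)^{-1}$, so that $\|Q_i-I\|_*\lesssim\eps$. The resolvent identity gives
\begin{equation}\label{high}
G=Q_1(PG+R)=(GP+R)\,Q_2\,.
\end{equation}
Inserting the second expression into the first, and using \eqref{Gbounds}, we obtain
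\begin{equation}\label{high2}
\bigl\|\chi_j\bigl(G-PGP-(1-P^2)G_0(z)\bigr)\chi_l\bigr\|\prec\eps\,,
\end{equation}
which completes the proof. \epf

For a deterministic operator $B$, define $\cS[B]=\E[VBV]$. Its blocks vanish for $|j-l|_\infty>2r_0$, and $\|\cS[B]\|\lesssim\sup\|\chi_jB\chi_l\|$, with the supremum over the remaining pairs. The next lemma takes the place of Gaussian integration by parts.

\begin{lemma}\label{lem:cavity}
Let $f$ be supported in $|x|\le\eps^{-3}$. Let $\phi=G(z)f$ and $\psi=G(z')f$, where $z'=\omega'+i\eta$, $\omega'\in\Omega'$. Then
\begin{equation}\label{cav1}
\bigl\|\E[V\phi]-\eps z\,\cS[\bG]\,\E\phi\bigr\|\lessapprox\eps^{2\sigma}\|W_\omega f\|\,,
\end{equation}
and for deterministic $B$,
\begin{multline}\label{cav2}
\Bigl|\E\la\psi,BV\phi\ra-\eps\,\E\bigl\la\psi,\bigl(zB\,\cS[\bG(z)]+\bar z'\cS[\bG(z')^*B]\bigr)\phi\bigr\ra\Bigr|\\
\lessapprox\eps^{2\sigma-1}\|B\|_*\|W_\omega f\|\,\|W_{\omega'}f\|\,.
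\end{multline}
\end{lemma}

\pf Take $\|B\|_*=1$ and fix $j$. Form $V^{(1)}$ by resampling the $Z_l$ with $|l-j|_\infty\le r_0$, and put $\Delta=V-V^{(1)}$. Form $V^{(2)}$ by resampling those with $|l-j|_\infty\le3r_0$, using new copies. Then $V^{(1)}$ is independent of $\chi_jV$, and $V^{(2)}$ is independent of the pair $(\chi_jV,\Delta)$. Both agree with $V$ off the support of $\tchi_j$. In particular $\E\la\psi^{(1)},B\chi_jV\phi^{(1)}\ra=0$, and the resolvent identity gives
$$
\E\la\psi,B\chi_jV\phi\ra=\eps z\,\E\la\psi,B\chi_jVG^{(1)}(z)\Delta\phi\ra
+\eps\bar z'\,\E\la\psi,\Delta G^{(1)}(z')^*B\chi_jV\phi^{(1)}\ra\,.
$$
On the right, replace $G^{(1)}$ by $\bG$ using Lemma \ref{lem:conc}. Then replace $\psi$ by $\psi^{(2)}$, and $\phi,\phi^{(1)}$ by $\phi^{(2)}$, using \eqref{local}. The error inside the expectation is
$$
\prec\eps^{1+2\sigma}\|\tchi_j\phi\|\sum_l\la j-l\ra^{-n-2}\|\chi_l\psi\|\,.
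$$
We can now average over $(\chi_jV,\Delta)$ with $V^{(2)}$ held fixed, and
$$
\E[\chi_jV\bG\Delta]=\chi_j\cS[\bG]\,,\qquad \E[\Delta\bG^*B\chi_jV]=\cS[\bG^*B]\chi_j\,.
$$
As $(\psi^{(2)},\phi^{(2)})$ has the law of $(\psi,\phi)$, the sum over $j$ produces the main term of \eqref{cav2}. The errors sum to $\prec\eps^{1+2\sigma}\|\phi\|\,\|\psi\|$, and \eqref{Gbounds} applies. For \eqref{cav1}, repeat the argument with $B=I$ and with $\psi$ an arbitrary deterministic element of $L^2$; the second term is then absent. \epf

The blocks of $G_0(\omega+i0)$ exist and are smooth in $\omega$, since the kernel of $P^2G_0$ is a Cauchy integral of a smooth function, apart from a harmless term from $\tau_\alpha=0$.

\begin{lemma}\label{lem:mean}
For all $j,l$ we have $\|\chi_j(\bG-G_0(\omega+i0))\chi_l\|\lessapprox\eps^{2\sigma}\la j-l\ra$.
\end{lemma}

\pf By stationarity, $\Xi=\omega^2\cS[\bG]$ is a Fourier multiplier. Its norm is $\lessapprox1$ and its kernel is supported in a fixed ball, so $|\Xi|+|\nabla\Xi|\lessapprox1$ by Bernstein's inequality. Moreover $\im\Xi\ge0$, since $\im G=\eta\,G^*MG$. For $\eta\le y\le1$ put
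$$
\cG_y(\xi)=\bigl(h(\xi)-\omega-iy-\eps^2\Xi(\xi)\bigr)^{-1}\,,\qquad d(\xi)=\min_\alpha|\tau_\alpha(\xi)-\omega|\,.
$$
Then $|\cG_y|\le1/y$, and $|\cG_y|\le2/d$ where $d\ge2\eps^2|\Xi|$. Thus $|\cG_y|\lessapprox(d+y)^{-1}\lessapprox W^2$, and $\|\chi_j\cG_\eta\|\lessapprox\eps^{-1}$. For $f$ supported in one cell, the mean of $(H-z-\eps zV)\phi=f$ and \eqref{cav1} give $\|\cG_\eta^{-1}\bG f-f\|\lessapprox\eps^{1+2\sigma}\|f\|$. Hence
$$
\|\chi_j(\bG-\cG_\eta)\chi_l\|\lessapprox\eps^{2\sigma}\,.
$$
By \eqref{high2}, it remains to compare the kernels of $P^2\cG_\eta$ and $P^2G_0(\omega+i0)$. Let $b=e^{ix\cdot\xi}p(\xi)^2$. Since $\xi\cdot\nabla h=h$,
$$
(\omega+iy)\,\cG_y^2=-\xi\cdot\nabla\cG_y-\cG_y-\eps^2\cG_y\,(\Xi-\xi\cdot\nabla\Xi)\,\cG_y\,.
$$
On $\supp p$, the integrals of $(d+y)^{-1}$ and $(d+y)^{-2}$ are $O(\log(2/y))$ and $O(1/y)$. As $\partial_y\cG_y=i\cG_y^2$, integration by parts gives $|\partial_y\int b\,\cG_y\,d\xi|\lessapprox\la x\ra$. We may therefore move from $y=\eta$ to $y=\eps$ at a cost $\lessapprox\eps\la x\ra$. At $y=\eps$, deleting $\Xi$ costs $\lessapprox\eps^2\int|b|(d+\eps)^{-2}\lesssim\eps$. The same identity with $\Xi=0$ then lets us descend to $y=0$. \epf

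\section{The Transport Equation}

The power spectrum of $V$ is the real analytic family of completely positive maps on matrices
$$
\cR(q)[B]=(2\pi)^{-n}\int e^{-iq\cdot x}\,\E\bigl[V(x)BV(0)\bigr]\,dx\,,
$$
and $\cS[b(D)]$ is the multiplier with symbol $\int\cR(\xi-\xi')[b(\xi')]\,d\xi'$. Let $\Sigma(\omega,\xi)$ be the symbol of $\omega^2\cS[G_0(\omega+i0)]$, which is smooth for $\omega\ne0$.

By an observable we mean a smooth symbol $a=\sum_\alpha a_\alpha$, with $a_\alpha=\Pi_\alpha a\Pi_\alpha$ vanishing unless $\tau_\alpha(\xi)\in\Omega$. The collision operator acts on observables by
\begin{equation}\label{collision}
(\cL a)_\alpha(\xi)=\Pi_\alpha\Bigl(i\,(a\Sigma-\Sigma^*a)+2\pi\omega^2\int\cR(\xi-\xi')\bigl[a(\xi')\,\delta_\omega(h(\xi'))\bigr]d\xi'\Bigr)\Pi_\alpha\,,
\end{equation}
where $\omega=\tau_\alpha(\xi)$. Let $\sv$ act on $a_\alpha$ as multiplication by $\nabla\tau_\alpha$, and for $K\in\R^n$ put
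$$
\cL_K=iK\cdot\sv+\cL\,.
$$
After a Fourier transform in position, $\partial_Ta=\cL_Ka$ is the adjoint of the radiative transport system.

The operator $\cL$ acts separately on each shell, that is, on the union of the surfaces $\tau_\alpha=\omega$. There $e^{T\cL}$ preserves positivity, since the flows of the two terms in \eqref{collision} do. It fixes the identity, since $\im G_0(\omega+i0)=\pi\delta_\omega(H)$. By the Russo--Dye theorem it is a contraction in the supremum norm, and by Trotter's formula so is $e^{T\cL_K}$.

In the coordinates $\xi=\omega\theta/\tau_\alpha(\theta)$, $|\theta|=1$, the operator $\cL_K$ consists of smooth multiplications and integral operators in $\theta$ with smooth kernels. Let $\partial$ be $\partial_\omega$ or a rotation field. The commutator of $\cL_K$ with $a_\alpha\mapsto\Pi_\alpha(\partial a_\alpha)\Pi_\alpha$ is of the same type, with norm $O(\la K\ra)$, and so are the higher commutators. Duhamel's formula and induction give
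\begin{equation}\label{Cm}
\|e^{T\cL_K}a\|_{C^m}\lesssim\la T\ra^m\la K\ra^m\|a\|_{C^m}\,.
\end{equation}

\begin{theorem}\label{thm:transport}
There is $\gamma\in(0,\frac14]$, depending only on $h$, with the following property. Let $u$ solve \eqref{system} with deterministic data $f$, where $\|f\|\le1$ and $f$ is supported in $|x|\le\eps^{-3}$. Let $a$ be an observable, $0\le T\le\eps^{-\gamma}$, and $|K|\le\eps^{-\gamma}$. Then, with $t=\eps^{-2}T$ and $\ell=\eps^2K$,
$$
\Bigl\|\,\la u(t),e^{i\ell\cdot x}a(D)u(t)\ra-\bigl\la f,e^{i\ell\cdot x}(e^{T\cL_K}a)(D)f\bigr\ra\Bigr\|_{L^2(\PP)}\le C\eps^\gamma\|a\|_{C^{n+2}}\,,
$$
where $C$ depends only on $h$, $r_0$ and $\omega_0$.
\end{theorem}

\pf Take $\|a\|_{C^{n+2}}\le1$ and $T,|K|\le\eps^{-\delta}$, so that $\eta t\le1$. We show that the left side is $\lessapprox\eps^{2\sigma}$; the theorem follows with $\gamma=\delta$ small enough.

For $\beta\in C_c^\infty(\R)$ write $\beta(\omega)=\int\check\beta(s)e^{-i\omega s}ds$. For real $\tau$ and $0\le s\le1/\eta$,
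\begin{equation}\label{laplace}
\begin{split}
\frac1{2\pi i}\int\frac{\beta(\omega)e^{-izs}}{\tau-z}\,d\omega&=e^{-i\tau s}\int_{-s}^\infty\check\beta(s')\,e^{-\eta s'-i\tau s'}ds'\\
&=e^{-i\tau s}\beta(\tau)+O\bigl(\eta+\la s\ra^{-2}\bigr)\,.
\end{split}
\end{equation}
If $\beta+i\eta\beta'$ is used on the left, then $\check\beta$ is multiplied by $1+\eta s'$, and the error improves to $O(\eta^2+\la s\ra^{-2})$. The resolvents of $\cH$ and $H$ at $\zeta$ differ by $O(\eps|\im\zeta|^{-2})$ for bounded $\zeta$, so the Helffer--Sj\"ostrand formula gives
\begin{equation}\label{calculus}
\|\beta(\cH)-\beta(H)\|\lesssim\eps\,.
\end{equation}
Fix a real $\beta_0\in C_c^\infty$, supported in $\Omega'$ and equal to $1$ on $\Omega$, and put
\begin{equation}\label{vdef}
v(s)=\beta_0(\cH)e^{-is\cH}M^{-1}f\,,\qquad \tilde v(s)=\frac1{2\pi i}\int\beta_0(\omega)e^{-izs}\,G(z)f\,d\omega\,.
\end{equation}
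Then $v$ solves \eqref{system}, $\|\dot v\|\lesssim1$, and $v=\beta_0(H)u+O(\eps)$. Since $[\beta_0(H),e^{i\ell\cdot x}]=O(|\ell|)$, we may replace $u(t)$ and $f$ by $v(t)$ and $v(0)$ in the statement. By \eqref{laplace}, $v=\tilde v+O(\eta+\la s\ra^{-2})$, and $\dot v$ has the same approximation with $-i\omega\beta_0$ in place of $\beta_0$.

For $J=e^{i\ell\cdot x}b(D)$, with $b$ bounded and compactly supported, the equation gives
\begin{equation}\label{deriv}
\frac d{ds}\la v,Jv\ra=i\la v,[H,J]v\ra-\eps\la v,JV\dot v\ra-\eps\la\dot v,VJv\ra\,.
\end{equation}
Suppose that $c_s(\xi)$ is supported in a fixed compact subset of $\R^n\setminus0$, that $|c_s|+\eps^{-1}|\partial_sc_s|\lessapprox1$, and that $\Pi_\alpha c_s\Pi_\alpha=0$ for all $\alpha$. Dividing its blocks by the differences of the eigenvalues, we can write $c_s=i[h,c_s']$, where $c'_s$ obeys the same bounds. Then \eqref{deriv} with $b=c_s'$ yields
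\begin{equation}\label{offdiag}
\Bigl|\int_{t_1}^{t_2}\la v,e^{i\ell\cdot x}c_s(D)v\ra\,ds\Bigr|\lessapprox1+\eps(t_2-t_1)\,.
\end{equation}

We first treat the mean. Let $b_s=e^{\eps^2(t-s)\cL_K}a$ and $J_s=e^{i\ell\cdot x}b_s(D)$. As $b_s$ commutes with $h$, \eqref{deriv} gives
\begin{equation}\label{balance}
\la v,J_sv\ra\Big|_{s=0}^{s=t}=\eps^2\int_0^t\bigl\la v,e^{i\ell\cdot x}\bigl(ih(K)b_s-\cL_Kb_s\bigr)(D)v\bigr\ra\,ds+N\,,
\end{equation}
where $N$ is the integral of the last two terms of \eqref{deriv}. Insert the approximations to $v$ and $\dot v$. With $\phi,\psi$ as in Lemma \ref{lem:cavity},
$$
N=\frac{i\eps}{4\pi^2}\iint\beta_0(\omega)\beta_0(\omega')\bigl(\omega\la\psi,BV\phi\ra-\omega'\la\psi,VB\phi\ra\bigr)\,d\omega\,d\omega'+O(\eps)\,,
$$
where $B=e^{i\ell\cdot x}b(D)$ and $b=\int_0^te^{i(\bar z'-z)s}b_s\,ds$. By \eqref{Cm} and an integration by parts in $s$,
$$
\|B\|_*\lesssim\|b\|_{C^{n+2}}\lessapprox(|\omega-\omega'|+\eta)^{-1}\,.
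$$
Call a term acceptable if it is $\lessapprox\eps^{2\sigma}\|b\|_{C^{n+2}}\|W_\omega f\|\,\|W_{\omega'}f\|$. By Schur's test and \eqref{Wbounds}, the double integral of such a term is $\lessapprox\eps^{2\sigma}$.

Apply \eqref{cav2} to $\la\psi,BV\phi\ra$ and to $\la\phi,B^*V\psi\ra$. In the resulting operators we may move $e^{i\ell\cdot x}$ to the left, since commutation with it multiplies the bound for a $(j,l)$ block by $O(|\ell|\la j-l\ra)$. We may then replace $\bG$ by $G_0(\omega+i0)$, by Lemma \ref{lem:mean}. Thus, up to acceptable terms,
\begin{equation}\label{reduced}
i\eps\,\E\bigl(\omega\la\psi,BV\phi\ra-\omega'\la\psi,VB\phi\ra\bigr)=\eps^2\,\E\la\psi,e^{i\ell\cdot x}\,\Gamma_b(\omega,\omega')\phi\ra\,,
\end{equation}
where $\Gamma_b$ is the multiplier
$$
\Gamma_b(\omega,\omega')=i\Bigl(b\,\Sigma(\omega)-\Sigma(\omega')^*b+\omega\omega'\cS\bigl[G_0(\omega'+i0)^*b-b\,G_0(\omega+i0)\bigr]\Bigr).
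$$
Multiply $\Gamma_b$ by cutoffs in $\omega$ and $\omega'$ that belong to $C_c^\infty(\R\setminus0)$ and equal $1$ on $\Omega'$. It is then bounded and Lipschitz in $(\omega,\omega')$, with constants $O(\|b\|_{C^2})$, since the Cauchy integral of a compactly supported $C^2$ function is Lipschitz. On the other hand,
$$
\|(H-\omega)\phi\|\lesssim\|f\|+\eps\|\phi\|\prec\|W_\omega f\|\,,\qquad \|(H-\omega')e^{-i\ell\cdot x}\psi\|\prec\|W_{\omega'}f\|\,.
$$
These bounds gain a factor $\eps$ over those for $\|\phi\|$ and $\|\psi\|$. With an acceptable error we may therefore replace $\Gamma_b$ in \eqref{reduced} by
$$
\Gamma_b^\flat=\sum_{\alpha,\alpha'}\Pi_{\alpha'}\,\Gamma_b(\tau_\alpha,\tau_{\alpha'})\,\Pi_\alpha\,.
$$
This symbol is linear in $b$ and has no other dependence on $\omega,\omega'$. Carrying out the frequency integrals, and returning from $\tilde v$ to $v$, we find
$$
\Bigl|\E N-\eps^2\,\E\int_0^t\la v,e^{i\ell\cdot x}\,\Gamma^\flat_{b_s}(D)v\ra\,ds\Bigr|\lessapprox\eps^{2\sigma}\,.
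$$
The diagonal blocks of $\Gamma^\flat_{b_s}$ are those of $\cL b_s$, and $\Pi_\alpha h(K)\Pi_\alpha=(K\cdot\nabla\tau_\alpha)\Pi_\alpha$. Hence \eqref{offdiag} applies to $c_s=ih(K)b_s-\cL_Kb_s+\Gamma^\flat_{b_s}$, and the mean of \eqref{balance} is $\lessapprox\eps^{2\sigma}$, as required.

It remains to bound the variance. If $t\le\eps^{-1/2}$, Duhamel's formula shows that $v(t)$ is within $O(\eps^{1/2})$ of the deterministic function $e^{-itH}\beta_0(H)f$. Otherwise we may use $\tilde v(t)$. Every bounded operator is a combination of four positive ones, so it suffices to treat $F=\la\tilde v(t),J\tilde v(t)\ra$ with $0\le J\le I$. Put $g=J\tilde v(t)$. By convexity,
$$
F-F^j\le2\re\la g,\tilde v(t)-\tilde v^j(t)\ra\lesssim\int_{\Omega'}\|\tchi_jG^*g\|\,\|r_j\|\,d\omega\,.
$$
By \eqref{local}, \eqref{Gbounds} and \eqref{Wbounds}, the $\ell^2_j$ norm of the right side is
$$
\prec\eps\int_{\Omega'}\|1_\Lambda G^*g\|_4\|Gf\|_4\,d\omega\prec\eps^{2\sigma}\int_{\Omega'}\|W_\omega g\|\,\|W_\omega f\|\,d\omega\lessapprox\eps^{2\sigma}\,,
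$$
and \eqref{ES} concludes the proof. \epf

\section{Diffusion and Equipartition of Modes}

We return to \eqref{elastic}--\eqref{medium}, with $n=3$. Let $\sC_0$ be the stiffness at $\eps=0$. The pair $u=(\rho_0^{1/2}\partial_tw,\,\sC_0^{-1/2}\sC\nabla^sw)$, a vector and a symmetric tensor, solves \eqref{system} with
$$
h(\xi)(u_1,u_2)=-\rho_0^{-1/2}\bigl((\sC_0^{1/2}u_2)\xi\,,\;\sC_0^{1/2}(u_1\odot\xi)\bigr)\,,
$$
where $\odot$ is the symmetric product. The field $V$ acts as $\nu_\rho$ on vectors, as $\nu_\mu$ on trace free tensors, and as $\nu_\kappa$ on multiples of $I$. The eigenvalues of $h$ are $0$, $\pm c_P|\xi|$ and $\pm c_S|\xi|$. For a nonzero eigenvalue $\tau$, the unit eigenvectors are
\begin{equation}\label{eigvec}
2^{-1/2}\bigl(e\,,\;-\rho_0^{-1/2}\tau^{-1}\sC_0^{1/2}(e\odot\xi)\bigr)\,,\qquad |e|=1\,,
\end{equation}
with $e\parallel\xi$ for $P$ and $e\perp\xi$ for $S$. Let $\Pi_P$ and $\Pi_S$ be the sums of the projections over the two signs, and $\Pi_0$ the projection onto the kernel. Up to $O(\eps)$ in $L^1$, $\frac12|\Pi_Pu|^2$ and $\frac12|\Pi_Su|^2$ are the energy densities of the two modes of $w$.

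From now on $f=(\rho_0^{1/2}w_1,\sC_0^{1/2}\nabla^sw_0)$. Then $u(0)=f+O(\eps)$, so Theorem \ref{thm:transport} applies to $u$. We set $e_f(\omega)=\la f,\delta_\omega(H)f\ra$. Since $\Pi_0f=0$, the integral of $e_f$ is $\|f\|^2$.

The shell of frequency $\omega$ consists of two spheres. On it we use the inner product
$$
(a,a')=\frac1{(2\pi)^3{\mathcal N}(\omega)}\int\tr\bigl(a^*a'\,\delta_\omega(h(\xi))\bigr)\,d\xi\,,\qquad
{\mathcal N}(\omega)=\frac{\omega^2}{2\pi^2}\bigl(c_P^{-3}+2c_S^{-3}\bigr)\,,
$$
for which $(1,1)=1$. We write $|a|_\omega$ for the norm, $[a]=(1,a)$, and $a^\perp=a-[a]$.

\begin{lemma}\label{lem:gap}
With at most one exceptional value of $|\omega|\ne0$, there is $\sd(\omega)>0$ such that $a_T=e^{T\cL_K}a$ satisfies
\begin{align}
|a_T|_\omega&\le C\,e^{-cT\min(|K|^2,1)}\,|a|_\omega\,,\label{hypo}\\
\bigl|a_T-e^{-\sd(\omega)T|K|^2}[a]\bigr|_\omega&\le C\bigl(e^{-cT}+|K|+T|K|^3\bigr)|a|_\omega\,.\label{diff}
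\end{align}
Moreover $\Pi_\alpha(\im\Sigma)\Pi_\alpha\ge c\,\Pi_\alpha$ on the shell. The constants $c,C>0$ are locally uniform in the non-exceptional $\omega$.
\end{lemma}

\pf For points $\xi,\xi'$ of the shell, with projections $\Pi,\Pi'$, write
$$
\Pi\,\cR(\xi-\xi')[\Pi'B\Pi']\,\Pi=\sum_kA_kBA_k^*\,.
$$
The map $\cR(-q)$ is the adjoint of $\cR(q)$ for the trace inner product, and $\Pi(\im\Sigma)\Pi$ is $\pi\omega^2$ times the integral of $\sum A_kA_k^*$ in $\xi'$. Expanding the square therefore shows that $-\re(a,\cL a)$ is a positive multiple of the integral, over pairs of points of the shell, of
\begin{equation}\label{dirichlet}
\sum_k\bigl|a(\xi)A_k-A_ka(\xi')\bigr|_{HS}^2\,.
\end{equation}
Let $\xi'=|\xi'|\theta$ lie on the $P$ sphere and $\xi$ on the $S$ sphere, and put $q=\xi-\xi'$. By \eqref{eigvec}, the matrix element of $V$ between the $P$ wave and the $S$ wave of polarization $e$ is
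$$
\tfrac12(e\cdot\theta)\Bigl(\nu_\rho+\frac{2c_S^2}{\omega^2}(\xi\cdot\xi')\,\nu_\mu\Bigr)
=\tfrac12(e\cdot\theta)\Bigl(\nu_\rho+\Bigl(1+\frac{c_S^2}{c_P^2}-\frac{c_S^2|q|^2}{\omega^2}\Bigr)\nu_\mu\Bigr).
$$
Let $s_\omega(q)$ be the power spectrum at $q$ of the last combination of $\nu_\rho$ and $\nu_\mu$. It is radial and real analytic on $\R^3$. If it vanished identically for two values of $|\omega|$, then subtraction would give $\nu_\mu=0$, and then $\nu_\rho=0$. So, apart from one value, $s_\omega>0$ off a discrete set of spheres.

Let $\theta^\perp$ be the component of $\theta$ orthogonal to $\xi$. For $\theta$ in a set of full measure these vectors span $\xi^\perp$, so the $P\leftrightarrow S$ terms alone make $\Pi(\im\Sigma)\Pi$ positive definite on both spheres. For the pair above, \eqref{dirichlet} equals $\frac14s_\omega(q)|(a_S(\xi)-a_P(\xi'))\theta^\perp|^2$. If this vanishes almost everywhere, then almost every vector of $\xi^\perp$ is an eigenvector of $a_S(\xi)$. Hence $a_S(\xi)$ is scalar and equal to $a_P(\xi')$, and $a$ is constant.

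Now $-\re\cL$ is nonnegative, is a compact perturbation of a positive definite operator, and has the constants as its kernel. Therefore $\cL1=\cL^*1=0$ and
$$
-\re(a,\cL a)\ge c\,|a^\perp|_\omega^2\,,
$$
locally uniformly in $\omega$ by continuity.

For \eqref{hypo} we use a modified norm, as in Dolbeault, Mouhot and Schmeiser (2015). Put $m=[a_T]$ and $m_1=(K\cdot\sv,a_T)$. Since $[K\cdot\sv]=0$ and $[(K\cdot\sv)^2]=c_0|K|^2$ with $c_0>0$, we have $|m_1|\lesssim|K|\,|a_T^\perp|_\omega$ and
$$
\dot m=im_1\,,\qquad \dot m_1=ic_0|K|^2m+O\bigl(|K|\la K\ra|a_T^\perp|_\omega\bigr)\,.
$$
Thus $\partial_T\im(\bar mm_1)\ge\frac12c_0|K|^2|m|^2-C\la K\ra^2|a_T^\perp|_\omega^2$. For small $c_1>0$, the quantity $|a_T|_\omega^2-c_1\la K\ra^{-2}\im(\bar mm_1)$ is comparable to $|a_T|^2_\omega$ and decays at the rate $c|K|^2\la K\ra^{-2}$.

For \eqref{diff} we may take $|K|\le1$. Solve $\cL^*\zeta=-K\cdot\sv$ with $[\zeta]=0$. Then $\zeta$ is Hermitian, and $(\zeta,K\cdot\sv)=-(\zeta,\cL^*\zeta)$ is a positive, rotation invariant quadratic form in $K$. We call it $\sd(\omega)|K|^2$. Duhamel's formula gives $|a_T^\perp|_\omega\lesssim(e^{-cT}+|K|)|a|_\omega$, while
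$$
\partial_T\bigl(m+i(\zeta,a_T)\bigr)=-(\zeta,K\cdot\sv\,a_T)=-\sd\,|K|^2m+O\bigl(|K|^2|a_T^\perp|_\omega\bigr)\,.
$$
As $\zeta=O(|K|)$, integration yields \eqref{diff}. \epf

Let $\Omega_0\subset\Omega$ be a compact set of non-exceptional frequencies, and $a$ an observable with frequencies in $\Omega_0$. Let $\delta<\gamma$, and take $t=\st\,t_*$ with $\frac12\le\st\le1$, and $\ell=k/L$. Then $T|K|^2=\st|k|^2$. Since $f$ has compact support, $e^{-i\ell\cdot x}f=f+O(|\ell|)$ and $\hat f$ is bounded. Theorem \ref{thm:transport} and \eqref{diff} give, for fixed $k$ and uniformly in $\st$,
\begin{equation}\label{limit}
\la u(t),e^{i\ell\cdot x}a(D)u(t)\ra\longrightarrow\int e^{-\sd(\omega)\st|k|^2}\,[a](\omega)\,e_f(\omega)\,d\omega\quad\text{in }L^2(\PP)\,.
\end{equation}
By \eqref{hypo} we also have, for $|\ell|\le\eps^{2-\gamma}$,
\begin{equation}\label{dominate}
\bigl|\E\la u(t),e^{i\ell\cdot x}a(D)u(t)\ra\bigr|\lesssim e^{-c|k|^2}+\eps^\gamma\,.
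\end{equation}

Take $a=\beta(h)^2\Pi_P$, with $\beta$ real and supported in $\Omega_0$. Then $[a]=\beta^2c_P^{-3}/(c_P^{-3}+2c_S^{-3})$, and the left side of \eqref{limit} is $\int e^{i\ell\cdot x}|\beta(H)\Pi_Pu|^2dx+O(|\ell|)$. By \eqref{calculus} and conservation of energy,
$$
\|(1-\beta(H))u(t)\|=\|(1-\beta(H))f\|+O(\eps)\,.
$$
The first term on the right is as small as we please for suitable $\omega_0$, $\Omega_0$ and $\beta$. The same argument applies to $\Pi_S$. Let
$$
{\mathsf k}_\omega(\st,X)=(4\pi\sd(\omega)\st)^{-3/2}\exp\bigl(-|X|^2/4\sd(\omega)\st\bigr)\,.
$$
Fourier inversion and dominated convergence now give the following.

\begin{theorem}\label{thm:equi}
Let $0<\delta<\gamma$, and let $\varphi$ be a Schwartz function or the constant $1$. Then, in $L^2(\PP)$ as $\eps\to0$,
$$
\int\varphi(x/L)\,|\Pi_Pu(t_*,x)|^2\,dx\longrightarrow\frac{c_P^{-3}}{c_P^{-3}+2c_S^{-3}}\iint\varphi(X)\,{\mathsf k}_\omega(1,X)\,e_f(\omega)\,dX\,d\omega\,.
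$$
For $\Pi_S$ the numerator $c_P^{-3}$ is replaced by $2c_S^{-3}$. In particular, the ratio of $S$ energy to $P$ energy tends in probability to $2(c_P/c_S)^3$.
\end{theorem}

\section{Coda Correlations and the Green's Function}

We first remove the spatial average from \eqref{limit}, in the medium without an inclusion. The results of Section 2 are used with the $\delta$ of \eqref{scales}, so that $\eta=1/t_*$, and $\delta$ is small compared to $\gamma$. Define
$$
\cI(\phi)=\sum_{j,l}\la j-l\ra^{-2}\|\chi_j\phi\|^2\|\chi_l\phi\|^2\,,\qquad
\varrho(\omega,\omega')=\min_{c,c'\in\{c_P,c_S\}}\Bigl|\frac{|\omega|}{c}-\frac{|\omega'|}{c'}\Bigr|\,.
$$

\begin{lemma}\label{lem:HS}
Let $G$ and $G'$ be the resolvents, at frequencies $\omega,\omega'\in\Omega'$, of two arbitrarily coupled copies of the medium. Let $\phi=Gf$ and $\phi'=G'f$, and let $r_j,r_j'$ be the corresponding sources in \eqref{local}, or their averages over the resampled variable. For a row vector $b\in C_c^\infty(\R^3\setminus0)$ put
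$$
Q(x)=\sum_j\bigl(b(D)Gr_j\bigr)(x)\,\overline{\bigl(b(D)G'r'_j\bigr)(x)}\,.
$$
Then
$$
\E\int\bigl(|\ell|+\varrho(\omega,\omega')+\eta_1\bigr)\,|\hat Q(\ell)|^2\,d\ell\lessapprox\eps^4\bigl(1+\E\,\cI(\phi)+\E\,\cI(\phi')\bigr)\,.
$$
\end{lemma}

\pf By Lemma \ref{lem:apriori} we may replace $G$ and $G'$ by $WYW$ and $W'Y'W'$, where $W'=W_{\omega'}$; the error is negligible because $b(D)$ maps $L^2$ to $L^4$. Let $B=\sum_jr_j\la r_j',\cdot\,\ra$. For a scalar test function $\varphi$,
\begin{equation}\label{trace}
\begin{split}
\Bigl|\int\varphi\,Q\,dx\Bigr|&=\bigl|\tr\bigl(Y'^*\,(W'b^*\varphi\,bW)\,Y\,(WBW')\bigr)\bigr|\\
&\lessapprox\|W'b^*\varphi\,bW\|_{HS}\,\|WBW'\|_{HS}\,.
\end{split}
\end{equation}
The symbol $W^2-1$ is radial, is supported in a fixed annulus, and has integral $O(|\log\eps|)$. Its kernel is thus $\lessapprox\la x\ra^{-1}$, and by \eqref{local},
$$
\|WBW'\|_{HS}^2=\sum_{j,l}\la r_j,W^2r_l\ra\la r_l',W'^2r_j'\ra\prec\eps^4\bigl(\cI(\phi)+\cI(\phi')\bigr)\,.
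$$
The square of the other factor in \eqref{trace} is at most $C\int|\hat\varphi|^2\,(F*F')\,d\ell$. Here $F$ is the radial function $\sum_c\bigl(\bigl||\xi|-|\omega|/c\bigr|+\eta_1\bigr)^{-1}$, restricted to a fixed ball, and $F'$ is the same function for $\omega'$. In three dimensions,
$$
F*F'(\ell)=\frac{2\pi}{|\ell|}\iint_{|r-r'|\le|\ell|\le r+r'}F(r)F'(r')\,rr'\,dr\,dr'\lessapprox\frac1{|\ell|}\,.
$$
If $|\ell|\le\frac12(\varrho+\eta_1)$, then in each term of $F(\xi)F'(\ell-\xi)$ one of the two factors is $O((\varrho+\eta_1)^{-1})$, and each factor has integral $O(|\log\eps|)$. Hence $F*F'\lessapprox(|\ell|+\varrho+\eta_1)^{-1}$ for all $\ell$, and the lemma follows by duality. \epf

The next lemma shows that the fluctuating part of $\phi$ is spread evenly. A function of norm $\eps^{-1}$, with constant modulus on a ball of radius $\eps^{-2}$, has fourth power integral of order $\eps^2$.

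\begin{lemma}\label{lem:L4}
For $\phi=Gf$ we have
$$
|P\,\E\phi(x)|\lessapprox\la x\ra^{-1}\,,\qquad \E\,\|P(\phi-\E\phi)\|_{L^4}^4\lessapprox\eps^2\,,\qquad \E\,\cI(\phi)\lessapprox1\,.
$$
\end{lemma}

\pf The operator $\bG$ is a Fourier multiplier. Apply Lemma \ref{lem:apriori} to constant vectors times a fixed bump function whose Fourier transform has no zero on $\supp p$. This shows that $\bG/W$ has norm $\lessapprox1$ in $L^2(\supp p)$. So does $W$, and hence $\int p\,|\bG|\,d\xi\lessapprox1$. By isotropy, $\bG(\xi)$ is equivariant under rotations, so on each sphere its modulus is constant and bounds all its angular derivatives. Stationary phase on spheres shows that the kernel of $P\bG$ is $\lessapprox\la x\ra^{-1}$, which gives the first estimate. Splitting the next sum at $|j|=\eps^{-2}$, and using $\|\E\phi\|\lessapprox\eps^{-1}$, we deduce that
$$
\cI(P\,\E\phi)\lessapprox\sum_j\la j\ra^{-1}\|\chi_jP\,\E\phi\|^2\lessapprox1\,.
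$$

Let $A$ denote the fourth moment in the statement, which is finite. Apply \eqref{ES} with $q=4$ at each $x$, and then Lemma \ref{lem:HS} with $G'=G$, letting $b$ run over the rows of $pI$. This gives
$$
A\lessapprox\eps^2\bigl(1+\E\,\cI(\phi)\bigr)\,.
$$
Since $\la x\ra^{-2}$ is positive definite, $\cI(\phi_1+\phi_2)\lesssim\cI(\phi_1)+\cI(\phi_2)$. Also $\cI(B\phi)\lesssim\|B\|_*^4\,\cI(\phi)$ by Cauchy--Schwarz. So \eqref{high} gives $\cI(\phi)\lessapprox1+\cI(P(\phi-\E\phi))$. Separating the pairs with $|j-l|\le r$ from the others, for any $r\ge1$, we obtain
$$
\E\,\cI(\phi)\lessapprox1+rA+r^{-2}\eps^{-4}\,.
$$
Take $r=\eps^{-2+C\delta}$, with $C$ so large that the term $rA$ can be absorbed when the last two displays are combined. Both remaining estimates follow. \epf

We can now identify the time averaged intensity at a single point. Put
$$
{\mathsf n}_X(\omega)=2\,e_f(\omega)\int_{1/2}^1{\mathsf k}_\omega(\st,X)\,d\st\,.
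$$

\begin{lemma}\label{lem:intensity}
Let $b(\xi)$ be a smooth row vector with $b\,\Pi_\alpha=0$ unless $\tau_\alpha(\xi)\in\Omega_0$, and let $a=\sum_\alpha\Pi_\alpha b^*b\,\Pi_\alpha$. With $\tilde v$ as in \eqref{vdef}, put
$$
y(t,x)=b(D)\tilde v(t,x)\,,\qquad F(x)=\frac2{t_*}\int_{t_*/2}^{t_*}|y(t,x)|^2\,dt\,.
$$
Then for each compact $\cK\subset\R^3\setminus0$,
$$
\int_\cK\E\,\Bigl|L^3F(LX)-\int[a](\omega)\,{\mathsf n}_X(\omega)\,d\omega\Bigr|\,dX\longrightarrow0\,.
$$
\end{lemma}

\pf Let $\Phi_\omega=b(D)G(z)f$. Then
$$
F=\iint\Theta(\omega,\omega')\,\Phi_\omega\overline{\Phi_{\omega'}}\,d\omega\,d\omega'\,,
$$
where $\Theta$ is supported in $\Omega'\times\Omega'$ and $|\Theta|\lesssim(1+t_*|\omega-\omega'|)^{-1}$. Thus $\int|\Theta|\,d\omega'\lessapprox\eps^2$.

We first show that $F$ is close to its mean. By convexity,
$$
(F-F^j)_+\le2\,\Bigl|\int c_\omega\;b(D)G(z)r_j\,d\omega\Bigr|\,,\qquad c_\omega=\int\Theta(\omega,\omega')\,\overline{\Phi_{\omega'}}\,d\omega'\,.
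$$
By \eqref{ES}, $\Var F(x)\le4\,\E\iint c_\omega\overline{c_{\omega'}}\,Q_{\omega\omega'}\,d\omega\,d\omega'$, where $Q_{\omega\omega'}$ is the function of Lemma \ref{lem:HS} for one medium at two frequencies. Since $b=bp$, Lemma \ref{lem:L4} shows that $c_\omega$ has norm $\lessapprox\eps^{5/2}$ in $L^4(\PP\times L\cK)$. By Lemmas \ref{lem:HS} and \ref{lem:L4}, $Q_{\omega\omega'}$ has norm $\lessapprox\eps^2\varrho^{-1/2}$ in $L^2(\PP\times\R^3)$. As $\varrho^{-1/2}$ is integrable, H\"older's inequality gives
$$
\int_{L\cK}\Var F\,dx\lessapprox\eps^7\,,\qquad \int_{L\cK}\E\,|F-\E F|\,dx\lessapprox L^{3/2}\eps^{7/2}\lessapprox\eps^{1/2}\,.
$$

Next write $\E F=F_0+F_1$, where $F_0$ and $F_1$ are the time averages of $|\E y|^2$ and $\Var y$. To bound $F_0$, apply Theorem \ref{thm:transport} to the system $h\oplus h$ with medium $V\oplus V'$, where $V'$ is an independent copy. Take data $(f,f)$, and call the solution $(u,u')$. Let $\beta$ be a real cutoff that equals $1$ on $\Omega_0$ and avoids the exceptional frequencies; we may assume $\supp\beta\subset\Omega$. Then
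$$
\|\beta(H)\,\E u\|^2=\E\la u',\beta(H)^2u\ra\,.
$$
This observable is off-diagonal between the two copies, so the integral term in \eqref{collision} vanishes on it. By the lower bound for $\im\Sigma$ in Lemma \ref{lem:gap}, it decays exponentially in $T$. Hence $\|F_0\|_{L^1}\lesssim\eps^\gamma$.

It now suffices to prove that $L^3F_1(LX)$ converges in $L^2(\R^3)$ to the stated limit. We use the Fourier transform, and write $\ell=k/L$. For $|\ell|\le\eps^{2-\gamma/10}$, the bound on $F_0$, and \eqref{offdiag} applied to $b^*b-a$, give
$$
\int e^{i\ell\cdot x}F_1\,dx=\frac2{t_*}\int_{t_*/2}^{t_*}\E\la u(t),e^{i\ell\cdot x}a(D)u(t)\ra\,dt+O(\eps^\gamma)\,.
$$
This range of $k$ has volume $\lessapprox\eps^{-3\gamma/10}$. By \eqref{limit}, \eqref{dominate} and dominated convergence, the restriction to it converges in $L^2(dk)$ to the Fourier transform of the limit.

For larger $\ell$ we use a covariance identity. Let $d_j$ be the identity minus integration in $Z_j$. Let $Z(s)$ arise from $Z$ by resampling each variable independently with probability $1-e^{-s}$. For square integrable $\Psi,\Psi'$,
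$$
{\rm Cov}(\Psi,\Psi')=\int_0^{s_0}\sum_j\E\bigl[(d_j\Psi)(Z)\,\overline{(d_j\Psi')(Z(s))}\bigr]ds+O\bigl(e^{-s_0}\|\Psi\|_{L^2(\PP)}\|\Psi'\|_{L^2(\PP)}\bigr)\,.
$$
Indeed, on a Hoeffding component that involves $m\ge1$ variables, the integrand acts as multiplication by $me^{-ms}$. Take $s_0=|\log\eps|^2$, $\Psi=\Phi_\omega(x)$ and $\Psi'=\Phi_{\omega'}(x)$. The remainder is negligible, and the integrand is $\E Q(x)$, with $Q$ as in Lemma \ref{lem:HS}. Therefore
$$
L^{3/2}\,\|\hat F_1\|_{L^2(|\ell|\ge\eps^{2-\gamma/10})}\lessapprox L^{3/2}\,\eps^2\cdot\eps^2\,\eps^{-1+\gamma/20}\lessapprox\eps^{\gamma/20}\,,
$$
which tends to zero when $\delta$ is small enough. \epf

We now add the inclusion. Let $U(x)$ be bounded, measurable, Hermitian and compactly supported, with $I+U\ge c>0$. Any local change of density and stiffness that keeps them bounded and uniformly positive has this form. Put
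$$
\cH_U=(I+U)^{-1}H\,,\qquad G_U(z)=\bigl(H-z(I+U)\bigr)^{-1}\,.
$$
The receivers are compactly supported functions $g_1,g_2\in L^2$. Let $\chi$ be the indicator of a ball containing the supports of $U$, $g_1$ and $g_2$. On $L^2$ of that ball, set
$$
A(z)=\chi G_0(z)\chi\,,\qquad S(z)=\bigl(I-zA(z)U\bigr)^{-1}\,.
$$
For $\im z>0$ the inverse exists, and $\chi G_U\chi=SA$. By deformation of the radial contour in $\xi$, $A$ continues analytically across $\R\setminus0$. The symbol of $zG_0+\Pi_0$ tends to zero at infinity, so $I-zAU$ is a compact perturbation of $I+\chi\Pi_0U$. The latter is invertible, because $\Pi_0(I+U)\Pi_0$ is coercive on the range of $\Pi_0$. By the analytic Fredholm theorem, $S(\omega)$ exists and is analytic off a discrete subset of $\R\setminus0$. We add this subset to the exceptional frequencies.

For the remaining real $\omega\ne0$ we have $SA-A^*S^*=S(A-A^*)S^*$. This is the generalized optical theorem,
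\begin{equation}\label{optical}
\chi\,\im G_U(\omega+i0)\,\chi=\pi\,S(\omega)\,\chi\,\delta_\omega(H)\,\chi\,S(\omega)^*\,;
\end{equation}
compare Margerin and Sato (2011).

\begin{theorem}\label{thm:coda}
Let $\delta>0$ be small enough. Let $u^X$ solve $(I+U+\eps V)\,i\partial_tu=Hu$, with the initial displacement and velocity of \eqref{elastic} translated by $LX$. Let $\beta\in C_c^\infty(\R\setminus0)$ be real and vanish near the exceptional frequencies, and put
$$
y_i(t)=\int\check\beta(t')\,\la g_i,u^X(t+t')\ra\,dt'\,,\qquad m_X(\omega)=\frac{\beta(\omega)^2\,{\mathsf n}_X(\omega)}{{\mathcal N}(\omega)}\,.
$$
Then for every $s\in\R$ and every compact $\cK\subset\R^3\setminus0$, as $\eps\to0$,
$$
\int_\cK\E\,\Bigl|\frac{2L^3}{t_*}\int_{t_*/2}^{t_*}y_1(t+s)\,\overline{y_2(t)}\,dt-\bigl\la g_1,e^{-is\cH_U}m_X(\cH_U)(I+U)^{-1}g_2\bigr\ra\Bigr|\,dX\longrightarrow0\,.
$$
\end{theorem}

\pf Choose $\omega_0$ so that $\Omega_0=\supp\beta$ lies in the interior of $\Omega$. By stationarity we may keep the source at the origin and translate $U$, $\chi$ and $g_i$ by $x=-LX$; a superscript $x$ denotes the translate. For small $\eps$ the source does not meet the inclusion. Thus $f_\eps=(M+U^x)u(0)$ is independent of $x$, and $\|f_\eps-f\|\lesssim\eps$. Let
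$$
\phi_U=\bigl(H-z(M+U^x)\bigr)^{-1}f_\eps\,,\qquad \beta_1=e^{-i\omega s}\beta\,,\qquad \beta_2=\beta\,.
$$
Write $\tilde y_1(t)=y_1(t+s)$ and $\tilde y_2=y_2$. The improved form of \eqref{laplace} shows that, for $t_*/2\le t\le t_*$,
$$
\tilde y_i(t)=\frac1{2\pi i}\int(\beta_i+i\eta\beta_i')\,e^{-izt}\,\la g_i^x,\phi_U\ra\,d\omega+O(\eta^2)\,.
$$
We have $\phi_U=Gf_\eps+zGU^x\phi_U$. By Lemmas \ref{lem:conc} and \ref{lem:mean}, $\chi^xG\chi^x$ is within $\eps^\sigma$ of the translate of $A(\omega)$, outside a negligible event. Put $g_i(\omega)=\overline{\beta_i(\omega)}\,S(\omega)^*g_i$. Then, outside that event,
$$
(\beta_i+i\eta\beta_i')\,\la g_i^x,\phi_U\ra=\la g_i(\omega)^x,Gf_\eps\ra+O\bigl(\eps^\sigma\|\chi^xGf_\eps\|\bigr)\,.
$$
As a function of $x$, the first term on the right is $\hat g_i(\omega,D)^*Gf_\eps$. Define
$$
b_i(\xi)=\sum_\alpha\hat g_i(\tau_\alpha(\xi),\xi)^*\,\Pi_\alpha(\xi)\,.
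$$
Since $\hat g_i$ is Lipschitz in $\omega$ uniformly in $\xi$, that term differs in $L^2(dx)$ from $\beta_0(\omega)b_i(D)Gf$ by
$$
O\bigl(\|G(f_\eps-f)\|+\|(H-\omega)Gf\|\bigr)=O\bigl(\|G(f_\eps-f)\|+\eps\|Gf\|+\|f\|\bigr)\,.
$$
Plancherel's theorem in $t$, together with \eqref{basic}, now gives
$$
\int_{-L\cK}\frac2{t_*}\int_{t_*/2}^{t_*}\E\,\bigl|\tilde y_i(t)-b_i(D)\tilde v(t,x)\bigr|^2\,dt\,dx\lesssim\eps^{2\sigma}+\eta+L^3\eta^4\longrightarrow0\,.
$$
Since $\|b_i(D)\tilde v(t)\|\lesssim1$, we may replace $\tilde y_i$ by $b_i(D)\tilde v$ in the correlation.

By polarization, and since ${\mathsf n}_X$ is even in $X$, Lemma \ref{lem:intensity} shows that the limit is $\int[a]\,{\mathsf n}_X\,d\omega$, where $a=\sum_\alpha\Pi_\alpha b_2^*b_1\Pi_\alpha$. By \eqref{optical},
$$
{\mathcal N}(\omega)\,[a](\omega)=\bigl\la g_1(\omega),\delta_\omega(H)g_2(\omega)\bigr\ra=\frac1\pi\,e^{-i\omega s}\beta(\omega)^2\,\bigl\la g_1,\im G_U(\omega+i0)\,g_2\bigr\ra\,.
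$$
This is \eqref{main}. Stone's formula for $\cH_U$ puts it in the stated form. \epf

We remark that the assumption that $\nu_\rho$ and $\nu_\mu$ do not both vanish is necessary for equipartition. If they do, \eqref{elastic} becomes $\rho_0\partial_t^2w=\mu_0\Delta w+\nabla((\lambda+\mu_0)\dv w)$, and the $S$ mode propagates freely however rough $\lambda$ is. This agrees with the factor $\nabla\mu$ in the conjugation operator of Brytik et al.~(2011). Our argument does not treat a free surface or a variable background, and it gives only a small range of $\delta$. Theorem \ref{thm:coda} holds for source positions outside a set of vanishing measure; we have not proved it for each fixed $X$.

\bigskip
\noindent{\Large\bf References}
\medskip

{\parindent=0pt \parskip=3pt

Bardos, C., Garnier, J., Papanicolaou, G.~(2008). Identification of Green's functions singularities by cross correlation of noisy signals. {\it Inverse Problems} 24:015011.

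Black, A., Drogin, R., Hern\'andez, F.~(2025). Self-consistent equations and quantum diffusion for the Anderson model. Preprint, arXiv:2506.06468.

Boucheron, S., Bousquet, O., Lugosi, G., Massart, P.~(2005). Moment inequalities for functions of independent random variables. {\it Ann.~Probab.} 33:514--560.

Brytik, V., de Hoop, M.V., Smith, H.F., Uhlmann, G.~(2011). Decoupling of modes for the elastic wave equation in media of limited smoothness. {\it Comm.~Partial Differential Equations} 36:1683--1693; arXiv:1009.0933.

Butz, M.~(2015). {\it Kinetic limit for wave propagation in a continuous, weakly random medium}. Ph.D.~thesis, Technische Universit\"at M\"unchen.

Campillo, M., Paul, A.~(2003). Long-range correlations in the diffuse seismic coda. {\it Science} 299:547--549.

Colin de Verdi\`ere, Y.~(2009). Semiclassical analysis and passive imaging. {\it Nonlinearity} 22:R45--R75.

de Hoop, M.V., S{\o}lna, K.~(2009). Estimating a Green's function from ``field-field'' correlations in a random medium. {\it SIAM J.~Appl.~Math.} 69:909--932.

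Dolbeault, J., Mouhot, C., Schmeiser, C.~(2015). Hypocoercivity for linear kinetic equations conserving mass. {\it Trans.~Amer.~Math.~Soc.} 367:3807--3828.

Erd\H os, L., Salmhofer, M., Yau, H.-T.~(2008). Quantum diffusion of the random Schr\"odinger evolution in the scaling limit. {\it Acta Math.} 200:211--277.

Erd\H os, L., Yau, H.-T.~(2000). Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation. {\it Comm.~Pure Appl.~Math.} 53:667--735.

Hennino, R., Tr\'egour\`es, N., Shapiro, N.M., Margerin, L., Campillo, M., van Tiggelen, B.A., Weaver, R.L.~(2001). Observation of equipartition of seismic waves. {\it Phys.~Rev.~Lett.} 86:3447--3450.

Lobkis, O.I., Weaver, R.L.~(2001). On the emergence of the Green's function in the correlations of a diffuse field. {\it J.~Acoust.~Soc.~Am.} 110:3011--3017.

Lukkarinen, J., Spohn, H.~(2007). Kinetic limit for wave propagation in a random medium. {\it Arch.~Ration.~Mech.~Anal.} 183:93--162.

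Lust-Piquard, F.~(1986). In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$. {\it C.~R.~Acad.~Sci.~Paris} 303:289--292.

Margerin, L., Sato, H.~(2011). Generalized optical theorems for the reconstruction of Green's function of an inhomogeneous elastic medium. arXiv:1103.1517.

Ryzhik, L., Papanicolaou, G., Keller, J.B.~(1996). Transport equations for elastic and other waves in random media. {\it Wave Motion} 24:327--370.

Spohn, H.~(1977). Derivation of the transport equation for electrons moving through random impurities. {\it J.~Stat.~Phys.} 17:385--412.

Stein, E.M.~(1993). {\it Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}. Princeton University Press.

Weaver, R.L.~(1982). On diffuse waves in solid media. {\it J.~Acoust.~Soc.~Am.} 71:1608--1609.

}

\end{document}
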